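\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\zo}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Ext}{\mathrm{Ext}}

\title{Explicit Lossless Expanders of Nearly Optimal Degree\\ for Every Set Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit unbalanced lossless expanders whose degree is nearly optimal for every set size. For all constants $\alpha,\eps>0$ and all $K\le N$, our graph has $N$ left vertices of degree
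\[
 D\le \frac{\log N}{\log K}\cdot 2^{\poly(\log\log\log N)},
\]
it has at most $D^2K^{1+\alpha}$ right vertices, and every set $S$ of at most $K$ left vertices has at least $(1-\eps)D|S|$ neighbors. This degree is optimal up to a factor $(\log N)^{o(1)}$. The expanders of Guruswami, Umans and Vadhan have the same bound on the right side, with degree $O((\log N\log K)^{1+1/\alpha})$.

Our neighbor functions are nonlinear, as they must be once the degree is $o(\log N)$. They come from a recursion that squares the quality of a condenser without lengthening its seed.
\end{abstract}

\section{Introduction}

We give explicit lossless expanders that remain close to optimal in degree however unbalanced they are. Consider a bipartite graph with $N$ left vertices, each of degree $D$, and $M$ right vertices. It is a \emph{$(K,\eps)$-lossless expander} if every set $S$ of at most $K$ left vertices has at least $(1-\eps)D|S|$ neighbors. When $M\approx K^{1+\alpha}$, a random graph achieves this with $D=O(\log N/\log K)$. Matching random graphs in the unbalanced regime is a basic open problem in pseudorandomness; see \cite{GUV09,Vad12,AK19}.

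Our main theorem comes within a factor $(\log N)^{o(1)}$ of this degree.

\begin{mtheorem}[Lossless expanders of nearly optimal degree]\label{thm:intro}
For all $\alpha,\eps>0$ there is a constant $c$ such that the following holds. For every sufficiently large $N=2^n$ and every $K=2^k$ with $1\le k\le n$, there is a $(K,\eps)$-lossless expander with $N$ left vertices,
\[
 D\le \frac{\log N}{\log K}\cdot 2^{(\log\log\log N)^c},
 \qquad\text{and}\qquad M\le D^2K^{1+\alpha}.
\]
The neighbors of a left vertex can be computed in deterministic time $\poly(\log N)$.
\end{mtheorem}

Theorem~\ref{thm:main} is a more precise version, which also allows subconstant $\eps$. For the lower bound, note that when $\eps<1/2$ distinct left vertices have distinct neighborhoods, so $D\ge\log N/\log M$. Thus only the factor $2^{\poly(\log\log\log N)}$ can be improved. For example, when $\log K=(\log N)^\theta$ we obtain degree $(\log N)^{1-\theta+o(1)}$, and this exponent is optimal for every $\theta\in[0,1]$.

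In coding terms, we obtain list-recoverable codes of rate $n^{-o(1)}$ on $n$ message bits whose output list is linear in the input list size $\ell$. This holds even for exponentially large $\ell$, over an alphabet of size about $\ell^{1+\alpha}$; see Appendix~\ref{app}.

\subsection{History of unbalanced expanders}

\paragraph{Constant imbalance.}
Capalbo, Reingold, Vadhan and Wigderson \cite{CRVW02} gave the first explicit constant-degree lossless expanders with $N/M=O(1)$. Simpler constructions are due to Golowich \cite{Gol24} and to Cohen, Roth and Ta-Shma \cite{CRT23}. Hsieh, Lubotzky, Mohanty, Reiner and Zhang \cite{HLMRZ25}, whose paper is our starting point, achieved lossless expansion from both sides at any constant imbalance. These constructions lift a small gadget to a large graph, and the gadget grows with $N/M$.

\paragraph{Large imbalance.}
Applications to storage schemes \cite{BMRV02}, hashing \cite{Sie04}, extractors \cite{TUZ07} and local cryptography \cite{AK19} need $M$ to be far smaller than $N$. In this regime the graphs of \cite{CRVW02} and of Ta-Shma, Umans and Zuckerman \cite{TUZ07} are quasipolynomially far from optimal in $D$ or in $M$. Guruswami, Umans and Vadhan \cite{GUV09} used Parvaresh--Vardy codes to obtain
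\[
 D=O\big((\log N\log K/\eps)^{1+1/\alpha}\big),\qquad M\le D^2K^{1+\alpha}.
\]
This is the closest earlier result, and we use it as a component. Kalev and Ta-Shma \cite{KT22} obtained similar parameters from multiplicity codes. Their graphs were later shown to expand from the right as well \cite{CGRZ24}.

\paragraph{The barrier for linear maps.}
The graphs of \cite{KT22}, and those of \cite{GUV09} in characteristic two, have linear neighbor functions. Linearity rules out sublogarithmic degree. Suppose the $y$-th neighbor of $x\in\F_2^n$ is $(y,C_y x)$, where $C_y$ is a matrix with $m<n$ rows. Any $\lfloor (n-1)/m\rfloor$ of these matrices have a common nonzero kernel vector. If $D\le k\lfloor (n-1)/m\rfloor$, then $k$ such vectors span a set of size at most $K$ on which every $C_y$ is at least two-to-one. So $m=O(k)$ and $\eps<1/2$ force $D=\Omega(\log N)$. Obstructions of this kind are well known in list recovery; see, e.g., \cite{HS26}.

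\subsection{Reducers}

We use the list-decoding view of expanders \cite{GUV09,Vad12}. A decoder knows a set $S$ of $2^h$ strings. It receives a random seed $y$ and a short hash $C(x,y)$ of some $x\in S$. We call $C$ an \emph{$h\to\ell$ reducer} if the decoder can usually narrow $x$ down to $2^\ell$ candidates. A $k\to0$ reducer gives a lossless expander whose degree is the number of seeds.

Reducers are easy to compose with independent seeds, but then their degrees multiply. Any one reducer that compresses by a factor $R$ needs about $R$ seeds, and this is our whole budget. So the main task is to use one seed many times.

\subsection{Our construction of lossless expanders}

The core is a \emph{squaring step}. It turns $h\to h/F$ reducers into $h\to h/(2F^2)$ reducers with \emph{the same seed length} and slightly longer output. After about $\log\log n$ steps the lists are so short that a linear hash finishes the job.

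Let the seed have $s$ bits. Encode $x$ by a folded Reed--Solomon code with $2^s$ symbols $x_j$. We call these symbols \emph{windows} and place them on the hypercube $\zo^s$. The new output has two parts.
\begin{enumerate}
\item For every window, output the old reducer applied to it. Also output a few hashes of it, using the hash of \cite{GUV09} with seeds \emph{computed from the adjacent windows}. This is the nonlinear part.
\item Output the one window selected by the true seed. Also output the old reducer applied to each dyadic block of windows that contains it.
\end{enumerate}
Iterating gives a lossless reducer with $k\cdot 2^{\poly(\log\log n)}$ output bits. A second phase, built from standard tools, shortens the output to $(1+\alpha)k$ bits.

\subsection{Overview of the analysis}

\paragraph{Free and rigid windows.}
The old reducer leaves $2^{h/F}$ candidates for a window $x_j$. The hash singles out the right one unless its seed lies in a bad set, and the bad set has far fewer than $2^{h/F}$ elements. If some adjacent window usually supplies a good seed, we call $j$ \emph{free}, and $x_j$ is recovered. Otherwise every adjacent window often supplies a bad seed. This confines the adjacent windows to a short list determined by $x_j$, and we call $j$ \emph{rigid}.

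If a noticeable fraction of the windows are free, the first part of the output nearly determines $x$. If not, most hypercube paths are entirely rigid. Following them, a single window narrows $x$ down to at most $2^{h/F}$ candidates. In this case we have gained a factor $F$ without looking at any output of the old reducer, and we may use it to gain a second factor $F$.

\paragraph{Climbing.}
The list just obtained depends on the seed, which chose the window. We avoid a fresh seed by decoding larger and larger blocks of windows. A block of $2^i$ windows does not depend on the last $i$ bits of the seed. Those $i$ bits are therefore fresh, and they are just enough to compress the next block to the length of about one window.

\paragraph{Earlier ideas.}
Using one part of a source as a seed for another goes back to Nisan and Zuckerman \cite{NZ96}. Win-win analyses of condensers appear in \cite{RSW06,LRVW03}. Our second phase combines somewhere condensers \cite{BKSSW10,Raz05,Zuc07}, trying all cut points \cite{NT99}, curve mergers \cite{DW11,DKSS13}, and repeated extraction \cite{WZ99}.

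\subsection{Discussion and future directions}

Theorem~\ref{thm:intro} does not match random graphs completely, and three questions remain. First, can the factor $2^{\poly(\log\log\log N)}$ be removed? For $K=N^{\Omega(1)}$ this would give constant degree. Second, can one have degree $(\log N)^{1+o(1)}$ together with $M=O(KD)$? Third, we prove expansion only from the left. We do not address two-sided expansion, or the question of ultra-lossless expanders raised in \cite{HLMRZ25}.

\section{Construction of lossless expanders}\label{sec:construction}

Logarithms are to base $2$. A map is \emph{explicit} if it is computable in deterministic time polynomial in $n$ and $\log(1/\eps)$. We pad strings with zeros whenever convenient.

\begin{definition}[Reducer]
A map $C:\zo^r\times\zo^s\to\zo^m$ is an \emph{$(h\to\ell,\eps)$-reducer} if for every $S\subseteq\zo^r$ with $|S|\le2^h$ there are lists $\Lambda(y,z)\subseteq\zo^r$, each of size at most $2^\ell$, such that
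\[
 \Pr_{y\in\zo^s}\big[x\notin\Lambda(y,C(x,y))\big]\le\eps\qquad\text{for every }x\in S.
\]
We say that $C$ acts on $r$ bits and has seed length $s$ and output length $m$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $\alpha>0$ there is a constant $c$ such that the following holds. Let $1\le k\le n$ be integers, let $0<\eps\le1/2$, and put
\[
 \lambda=\log\log(4n)+\log(1/\eps).
\]
There is an explicit $(k\to0,\eps)$-reducer on $n$ bits with seed length at most $\log(n/k)+\lambda^c$ and output length at most $(1+\alpha)k+\lambda^c$.
\end{theorem}

To deduce Theorem~\ref{thm:intro}, join $x$ to the $D=2^s$ vertices $(y,C(x,y))$. Each $x\in S$ has at least $(1-\eps)D$ neighbors whose list is $\{x\}$, so the graph is a lossless expander. Adding $\lceil\lambda^c\rceil$ unused seed bits ensures that $M\le D^2K^{1+\alpha}$.

\subsection{The ingredients}

Reducers with independent seeds compose in two ways.

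\begin{fact}\label{fact:compose}
Let $C_1$ and $C_2$ be reducers with errors $\eps_1$ and $\eps_2$.
\begin{enumerate}
\item If $C_1$ is $h\to\mu$ and $C_2$ is $\mu\to\ell$, then $(C_1(x,y_1),C_2(x,y_2))$ is an $(h\to\ell,\eps_1+\eps_2)$-reducer.
\item If both are $h\to0$, then $C_2(C_1(x,y_1),y_2)$ is an $(h\to0,\eps_1+\eps_2)$-reducer.
\end{enumerate}
\end{fact}
\begin{proof}
In the first case, decode $C_2$ with respect to the list produced by $C_1$. In the second, decode $C_2$ with respect to the set $C_1(S,y_1)$, and then decode $C_1$.
\end{proof}

We use the expanders of \cite{GUV09} in the following form. The point is that the number of bad seeds does not grow with the seed length $b$.

\begin{lemma}[Hashing with few bad seeds]\label{lem:hash}
For all positive integers $r,b,e,\nu$ there is a map $H:\zo^r\times\zo^b\to\zo^{b\nu}$, computable in time $\poly(r,b,e,\nu)$, with the following property. For every $U\subseteq\zo^r$ with $|U|\le2^{e\nu}$ there is a function $\Dec_U$ such that
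\[
 \big|\{z\in\zo^b:\Dec_U(z,H(u,z))\ne u\}\big|\le r\nu2^e\qquad\text{for every }u\in U.
\]
\end{lemma}
\begin{proof}
Let $q=2^b$. View $u$ as a polynomial over $\F_q$ of degree less than $r$, fix an irreducible polynomial $E$ of degree $r$, and let $H(u,z)=\big((u^{2^{ei}}\bmod E)(z)\big)_{0\le i<\nu}$. By \cite[Theorem~3.3]{GUV09}, in the graph joining $u$ to the vertices $(z,H(u,z))$, every set of size at most $2^{e\nu}$ expands by a factor of at least $A=q-(r-1)(2^e-1)\nu$. If $A\le0$ there is nothing to prove. Otherwise Hall's theorem assigns $A$ private neighbors to each $u\in U$. Let $\Dec_U$ map these to $u$.
\end{proof}

\begin{corollary}[\cite{GUV09}]\label{cor:guv}
For $1\le k\le r\le n$ there is an explicit $(k\to0,\eps)$-reducer on $r$ bits with seed length $b=O_\alpha(\log(r/\eps))$ and output length at most $(1+\alpha)k+b$.
\end{corollary}
\begin{proof}
Take $g=\lceil\log(rk/\eps)\rceil$, $e=\lceil g/\alpha\rceil$, $b=e+g$ and $\nu=\lceil k/e\rceil$.
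\end{proof}

The next lemma is the heart of the paper. It has the right seed length but a somewhat long output, and it is proved in Section~\ref{sec:coarse}.

\begin{lemma}[Coarse reducer]\label{lem:coarse}
There is an absolute constant $c_0$ such that the following holds whenever $\lambda^{c_0}\le\log n$. For all integers $1\le k\le r\le n$ there is an explicit $(k\to0,\eps)$-reducer on $r$ bits with seed length at most $\log(r/k)+O(\lambda^5)$ and output length at most $k\cdot2^{O(\lambda^4)}$.
\end{lemma}

The last ingredient wastes almost none of its output, and it is cheap when $r/h$ is small. It is proved in Section~\ref{sec:tight}.

\begin{lemma}[Tight reducer]\label{lem:tight}
For every $0<\alpha\le1/4$ there is a constant $c_1$ such that the following holds. If $0<\delta\le1/2$ and $r\ge h\ge(2r/(\delta h))^{c_1}$, then there is an
\[
 \Big(h\to h-(1-2\alpha)\frac h{16},\ \delta\Big)\text{-reducer}
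\]
on $r$ bits with seed length $O_\alpha(\log(2r/(\delta h)))$ and output length at most $h/16$. It is computable in time $\poly(r)$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

Assume $\alpha\le1/4$. Hidden constants in this proof may depend on $\alpha$. Since $\lambda\ge2$, they can be absorbed into the exponent $c$. If $\lambda^{c_0}>\log n$, then Corollary~\ref{cor:guv} already proves the theorem, so assume $\lambda^{c_0}\le\log n$. Let $Q=2^{O(\lambda^4)}\ge2$ be the factor in the output length of Lemma~\ref{lem:coarse}.

\paragraph{First phase.}
Apply Lemma~\ref{lem:coarse} to the input, or keep the input if it is shorter. This uses $\log(n/k)+O(\lambda^5)$ seed bits and gives a string of length $r$ with $k\le r\le\min\{n,kQ\}$. By Fact~\ref{fact:compose}(2), it remains to construct a $k\to0$ reducer on $r$ bits with seed length $\poly(\lambda)$. If $\log k=O(\lambda^4)$, Corollary~\ref{cor:guv} does this. So we may assume that $\log k\ge c'\lambda^4$ for a large constant $c'=c'(\alpha)$.

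\paragraph{Second phase.}
Put $h_0=k$ and $h_{i+1}=h_i-(1-2\alpha)h_i/16$. Let $I=O(\lambda^4)$ be the first index with $h_I\le\alpha k/Q$. For $i<I$ we have $r/h_i\le Q^2/\alpha$. So Lemma~\ref{lem:tight} applies with $\delta=\eps/I$, and gives an $h_i\to h_{i+1}$ reducer with seed length $O(\lambda^4)$. Lemma~\ref{lem:coarse} gives a $(\lceil h_I\rceil\to0,\eps)$-reducer with seed length $O(\lambda^5)$ and output length at most $\lceil h_I\rceil Q\le2\alpha k$.

Combine these $I+1$ reducers by Fact~\ref{fact:compose}(1). The seed length is $O(\lambda^8)$, and the output length is at most
\[
 \sum_{i<I}\frac{h_i-h_{i+1}}{1-2\alpha}+2\alpha k\le(1+6\alpha)k.
\]
The total error of the two phases is at most $3\eps$. Rescaling $\alpha$ and $\eps$ completes the proof.\qed

\section{Reducers that reuse their seed}\label{sec:coarse}

In this section we prove Lemma~\ref{lem:coarse}.

\paragraph{Notation and parameters.}
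Let $L=100\lceil\log n\rceil$ and $T=\lceil\log\log n\rceil+1$. Let $\delta$ be the largest power of two that is at most $\eps(2L)^{-T-1}$, and let $P=L^{11}/\delta^2$. For $0\le t\le T$ put
\[
 F_t=2^{2^t-1},\qquad \kappa_t=L^5(2L)^t,\qquad \eps_t=(2L)^t\delta.
\]
Then $F_0=1$, $F_{t+1}=2F_t^2$ and $F_T\ge n$. The quantities $1/\delta$, $P$ and $\kappa_T$ are all $2^{O(\lambda^2)}$. Taking $c_0$ large, we may assume that $n$ is large and that $8/\delta$, $\kappa_T$ and $P^T$ are at most $n$.

We need a list-recoverable code. The following is a form of the theorem of Guruswami and Rudra \cite{GR08}, and we include a proof in Section~\ref{sec:frs}.

\begin{lemma}\label{lem:code}
Let $r,s,k$ be integers with $1\le r\le n^4$, $1\le 2^s\le n$ and $L\le k\le n$. There is an explicit code $x\mapsto(x_j)_{j\in\zo^s}$ on $r$ message bits, with symbols of length $m$, such that:
\begin{enumerate}
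\item $r/2^s\le m\le(L^2/\delta)(r/2^s+k)$.
\item For every integer $a\in[L,k]$ and all sets $W_j\subseteq\zo^m$ of size at most $2^a$, at most $2^{aL}$ messages $x$ satisfy $x_j\in W_j$ for at least $\delta2^s$ indices $j$.
\end{enumerate}
\end{lemma}

\subsection{Climbing}

Suppose a random symbol of an encoding of $x$ gives a list containing $x$. The next lemma shrinks this list with no additional randomness.

\begin{lemma}[Climbing]\label{lem:climb}
Let $x\mapsto(x_j)_{j\in\zo^s}$ be any map from $\zo^r$ to tuples of $m$-bit symbols, where $r\le2^{s+1}m$. For $0\le i\le s$, let $R_i$ be a $(\mu+s\to\ell,\eta)$-reducer on $2^{i+1}m$ bits with seed length $i$.

There is a map $C(x,j)$, whose output consists of $x_j$ and one output of each $R_i$, with the following property. For any sets $\Lambda_j(v)\subseteq\zo^r$ of size at most $2^\mu$, there are lists $\Lambda'(j,z)$ of size at most $2^{(s+1)\ell}$ such that every $x\in\zo^r$ satisfies
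\[
 \Pr_j\big[x\notin\Lambda'(j,C(x,j))\big]\le\Pr_j\big[x\notin\Lambda_j(x_j)\big]+(s+1)\eta.
\]
\end{lemma}
\begin{proof}
For $0\le i\le s$ write $j=(p_i,y_i)$, where $y_i$ consists of the last $i$ bits. Let $w_i(x)=(x_{(p_i,y)})_{y\in\zo^i}$ be the block of $2^i$ symbols containing $x_j$. Let $w_{s+1}(x)$ be $x$ itself, padded to $2^{s+1}m$ bits. Both $w_i$ and $w_{i+1}$ depend on $j$ only through $p_i$. Define
\[
 C(x,j)=\big(x_j,\ R_0(w_1(x),y_0),\ \dots,\ R_s(w_{s+1}(x),y_s)\big).
\]
For a prefix $p_i$ and a candidate value $v=(v_y)_{y\in\zo^i}$ of $w_i$, let
\[
 S_{p_i,v}=\Big\{w_{i+1}(x'):x'\in\bigcup_{y\in\zo^i}\Lambda_{(p_i,y)}(v_y)\Big\}.
\]
This set has at most $2^{\mu+s}$ elements and does not depend on $y_i$.

The decoder knows $w_0=x_j$. For $i=0,\dots,s$, it replaces each candidate $v$ for $w_i$ by at most $2^\ell$ candidates for $w_{i+1}$, obtained by decoding the output of $R_i$ with respect to $S_{p_i,v}$. It ends with at most $2^{(s+1)\ell}$ candidates for $x$.

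Fix $x$. Say that step $i$ \emph{errs} if $w_{i+1}(x)$ belongs to $S_{p_i,w_i(x)}$ but not to the list decoded with respect to this set. For each fixed $p_i$, this has probability at most $\eta$ over $y_i$. If $x\in\Lambda_j(x_j)$, then $w_{i+1}(x)\in S_{p_i,w_i(x)}$ for all $i$. If in addition no step errs, then $x$ is in the final list.
\end{proof}

\subsection{The squaring step}

\begin{lemma}\label{lem:square}
Fix an integer $k$ with $\kappa_T\le k\le n$, and let $0\le t\le T$. For all $r\le n^3P^{T-t}$, all $s$ with $1\le2^s\le n$, and all $0\le h\le k$, there is an
\[
 (h\to h/F_t+\kappa_t,\ \eps_t)\text{-reducer}
\]
on $r$ bits with seed length $s$ and output length at most $P^t(r/2^s+k2^{ts})$. It is computable in time $2^{(s+1)t}\poly(n)$.
\end{lemma}

\begin{proof}
We use induction on $t$. For $t=0$, output nothing and take $S$ as the list. Assume the statement for some $t<T$, and let $r,s,h$ be parameters for level $t+1$. If $s=0$, output $x$. From now on $1\le s\le L/100$. Put
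\[
 \mu=h/F_t+\kappa_t,\qquad e=\lceil\mu/L^5\rceil,\qquad a=e+L,\qquad h'=aL^3+s.
\]
Since $\mu\le2k$ and $k\ge L^5$,
\begin{equation}\label{eq:h}
 h'\le2aL^3\le2\mu/L^2+4L^4\le k.
\end{equation}

\paragraph{The construction.}
We use the following maps.
\begin{itemize}
\item The code $x\mapsto(x_j)_{j\in\zo^s}$ of Lemma~\ref{lem:code} on $r$ bits. Its symbols, the \emph{windows}, have length $m$.
\item The code $v\mapsto(Z(v,y))_{y\in\zo^s}$ of Lemma~\ref{lem:code} on $m$ bits. Its symbols have length $b$.
\item The level-$t$ reducer $C_t$ on $m$ bits with seed length $s$, which is $h\to\mu$.
\item For $0\le i\le s$, the level-$t$ reducer $R_i$ on $2^{i+1}m$ bits with seed length $i$, which is $h'\to h'/F_t+\kappa_t$.
\item The hash $H$ of Lemma~\ref{lem:hash} with parameters $(m,b,e,L^5)$.
\end{itemize}
All input lengths are admissible, because $2^{s+1}m\le2(L^2/\delta)(r+n^2)\le n^3P^{T-t}\le n^4$. The hash handles sets of size $2^\mu$, with at most $mL^52^e\le2^a$ bad seeds per element.

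Write $j\sim j'$ if $j,j'\in\zo^s$ differ in exactly one coordinate. On input $x$ and seed $y\in\zo^s$, the new reducer outputs:
\begin{enumerate}
\item[(I)] for every $j$, the strings $C_t(x_j,y)$ and $Z(x_j,y)$, and the hashes $H(x_j,Z(x_{j'},y))$ for all $j'\sim j$;
\item[(II)] the string $C(x,y)$ of Lemma~\ref{lem:climb}, formed from the windows and the reducers $R_i$.
\end{enumerate}

\paragraph{Free and rigid windows.}
Fix $S\subseteq\zo^r$ with $|S|\le2^h$. For each $j$, let $U_j(y,z)$ be the lists of $C_t$ for the set $\{x_j:x\in S\}$. For $u\in\zo^m$ and a seed $y$, put $U=U_j(y,C_t(u,y))$ and define
\[
 B_j(u,y)=\begin{cases}\{z\in\zo^b:\Dec_U(z,H(u,z))\ne u\}&\text{if }u\in U,\\ \varnothing&\text{otherwise.}\end{cases}
\]
Then $|B_j(u,y)|\le2^a$. Next define
\[
 E_j(u)=\big\{v\in\zo^m:Z(v,y)\in B_j(u,y)\text{ for at least }\delta2^s\text{ seeds }y\big\}.
\]
Lemma~\ref{lem:code}, applied to the code $Z$, gives
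\begin{equation}\label{eq:E}
 |E_j(u)|\le2^{aL}.
\end{equation}
For $x\in S$, call $j$ \emph{rigid} if $x_{j'}\in E_j(x_j)$ for every $j'\sim j$, and \emph{free} otherwise. This classification depends on $S$ and $x$, but not on the seed. That is why parts (I) and (II) may share a seed: each $x$ will rely on only one of them.

\begin{claim}\label{claim:free}
Part (I) determines a list of size at most $2^{L^2}$ with the following property. If $x\in S$ has at least $2\delta2^s$ free indices, then the list contains $x$ with probability at least $1-2(\eps_t+\delta)$.
\end{claim}
\begin{proof}
For each $j$, the decoder finds $U=U_j(y,C_t(x_j,y))$ and forms the set
\[
 W_j=\big\{\Dec_U\big(Z(x_{j'},y),H(x_j,Z(x_{j'},y))\big):j'\sim j\big\}.
\]
It lists all $x'$ such that $x'_j\in W_j$ for at least $\delta2^s$ indices $j$. Since $|W_j|\le s\le2^L$, Lemma~\ref{lem:code} bounds the list size by $2^{L^2}$.

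Let $j$ be free, and choose $j'\sim j$ with $x_{j'}\notin E_j(x_j)$. Except with probability $\eps_t+\delta$, we have both $x_j\in U$ and $Z(x_{j'},y)\notin B_j(x_j,y)$. In that case $x_j\in W_j$. By Markov's inequality, except with probability $2(\eps_t+\delta)$, this holds for at least half of the free indices. Then $x$ is listed.
\end{proof}

\begin{claim}\label{claim:rigid}
There are sets $\Lambda_j(u)\subseteq\zo^r$ of size at most $2^{aL^3}$ with the following property. If $x\in S$ has fewer than $2\delta2^s$ free indices, then $\Pr_j[x\notin\Lambda_j(x_j)]\le4\delta s$.
\end{claim}
\begin{proof}
For $j,j^*\in\zo^s$ and $0\le i\le s$, let $\pi_i$ consist of the first $i$ bits of $j^*$ followed by the last $s-i$ bits of $j$. This is a path from $\pi_0=j$ to $\pi_s=j^*$ whose consecutive vertices are equal or adjacent.

Define a set $W_{j,j^*}(u)$ as follows. Start with $W=\{u\}$. For $i=0,\dots,s-1$, if $\pi_{i+1}\ne\pi_i$, replace $W$ by $\bigcup_{v\in W}E_{\pi_i}(v)$. By \eqref{eq:E}, the final set has size at most $2^{aLs}\le2^{aL^2}$. Let
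\[
 \Lambda_j(u)=\big\{x':x'_{j^*}\in W_{j,j^*}(u)\text{ for at least half of all }j^*\big\}.
\]
By \eqref{eq:h} we have $aL^2\le k$, so Lemma~\ref{lem:code} gives $|\Lambda_j(u)|\le2^{aL^3}$.

If $\pi_0,\dots,\pi_{s-1}$ are all rigid for $x$, then $x_{j^*}\in W_{j,j^*}(x_j)$. When $j$ and $j^*$ are independent and uniform, each $\pi_i$ is uniform, so the probability that one of them is free is at most $2\delta s$. By Markov's inequality, for all but a $4\delta s$ fraction of the $j$, at least half of the $j^*$ give an entirely rigid path. For these $j$ we have $x\in\Lambda_j(x_j)$.
\end{proof}

\paragraph{Error and list size.}
Apply Lemma~\ref{lem:climb} to the sets of Claim~\ref{claim:rigid}. This decodes a list from part (II). Our final list is the union of this list and the list of Claim~\ref{claim:free}. Every $x\in S$ falls under one of the two claims, so it is missed with probability at most
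\[
 \max\big\{2(\eps_t+\delta),\ 4\delta s+(s+1)\eps_t\big\}\le\eps_{t+1}.
\]
By \eqref{eq:h}, the logarithm of the list size is at most
\begin{align*}
 L^2+(s+1)\Big(\frac{h'}{F_t}+\kappa_t\Big)
 &\le L^2+\frac{2\mu}{LF_t}+4L^5+L\kappa_t\\
 &\le\frac{h}{2F_t^2}+\kappa_t+5L^5+L\kappa_t
 \ \le\ \frac h{F_{t+1}}+\kappa_{t+1}.
\end{align*}

\paragraph{Output length and running time.}
Put $A=L^2/\delta$ and $G=r/2^s+k2^{(t+1)s}$. Then $m\le AG$ and $2^sb\le A(m+k2^s)\le2A^2G$. Part (I) has length at most
\[
 2^sP^t(m/2^s+k2^{ts})+2^sb(1+sL^5)\le2AP^tG+2L^6A^2G.
\]
Part (II) has length at most
\[
 m+(s+1)P^t(2m+k2^{ts})\le4LAP^tG.
\]
The total is at most $8L^6A^2P^tG\le P^{t+1}G$. Finally, we make $2^s+s+1\le2^{s+1}$ calls to level $t$, each with seed length at most $s$, and do $\poly(n)$ other work.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:coarse}}

At level $T$ the lists have size at most $2^{2\kappa_T}$. To reduce them to single strings we use a reducer that is efficient for very small sets.

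\begin{lemma}\label{lem:small}
For integers $1\le h\le n^2$, $r\le n^4$ and $i$ with $1\le2^i\le n$, there is an explicit $(h\to0,\delta)$-reducer on $r$ bits with seed length $i$ and output length at most $(4Lh^2/\delta)(r/2^i+1)$.
\end{lemma}
\begin{proof}
If $2^i<1/\delta$, output the input. Otherwise take $H$ from Lemma~\ref{lem:hash} with $e=1$, $\nu=h$ and $b=\max\{i,\lceil\log(2rh/\delta)\rceil\}\le L$. Let $C(x,y)$ list the values $H(x,z)$ for all $z\in\zo^b$ that begin with $y$. Its length $2^{b-i}bh$ satisfies the stated bound. Each element has at most $\delta2^b$ bad seeds, so every set $S$ with $|S|\le2^h$ satisfies
\[
 \sum_y|C(S,y)|\ge2^{i-b}\sum_z|H(S,z)|\ge(1-\delta)2^i|S|.
\]
The number $(1-\delta)2^i$ is an integer. Hall's theorem therefore gives a decoder, as in Lemma~\ref{lem:hash}.
\end{proof}

We now prove Lemma~\ref{lem:coarse}. If $r\le\kappa_T$, output the input. Otherwise we may replace $k$ by $\max\{k,\kappa_T\}$, which costs only a factor $2^{O(\lambda^2)}$ in the output length.

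\paragraph{One stage.}
Let $s=\lfloor\log(r/k)/(T+1)\rfloor$, so that $k2^{Ts}\le r/2^s$. Lemma~\ref{lem:square} with $t=T$ and $h=k$ gives a $(k\to2\kappa_T,\eps_T)$-reducer $C_T$ with seed length $s$. After padding, its output length $m$ satisfies $r/2^s\le m\le2P^Tr/2^s$. It is explicit because $2^{(s+1)T}\le2^Tn$.

Apply Lemma~\ref{lem:climb} to the symbols $x_j=C_T(x,j)$, using the reducers of Lemma~\ref{lem:small} with $h=2\kappa_T+s$. The result is a $k\to0$ reducer with seed length $s$ and error at most $\eps_T+(s+1)\delta\le2\eps_T$. Its output length is at most $Br/2^s$, where $B=2^{O(\lambda^3)}$ does not depend on $r$. We pad the output to at least $k$ bits.

\paragraph{Iterating.}
Compose such stages by Fact~\ref{fact:compose}(2). Let $g=\log(r/k)$ for the current length $r$, and let $g'\ge0$ be its value after the next stage. Then
\[
 g'\le g-s+\log B\le g-\frac g{T+1}+\log(2B).
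\]
Continue as long as $g\ge2(T+1)\log(2B)$. Each stage then multiplies $g$ by at most $1-\frac1{2(T+1)}$. Since initially $g\le\log n$, there are $O(\lambda^2)\le L$ stages, and the final length is at most $k\cdot2^{O(\lambda^4)}$.

A stage uses $s\le g-g'+\log B$ seed bits. These bounds telescope to $\log(r/k)+O(\lambda^5)$, where $r$ is the original length. The total error is at most $2L\eps_T\le\eps$.\qed

\section{Tight reducers}\label{sec:tight}

In this section we prove Lemma~\ref{lem:tight}. We first build a few strings, at least one of which avoids any given small set for most inputs. We then merge them along a curve. We rely on three known results.

\begin{fact}[Incidences; \cite{BKT04,BGK06}, and \cite{Zuc07} for these fields]\label{fact:inc}
For every $\beta>0$ there is $\gamma>0$ such that the following holds. If $p$ is prime and $q=2^p$, then at most $M\le q^{2-\beta}$ points and at most $M$ lines in $\F_q^2$ have $O_\beta(M^{3/2-\gamma})$ incidences.
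\end{fact}

\begin{fact}[Extractors; \cite{GUV09}]\label{fact:ext}
There is an absolute constant $c_2$ such that for all integers $g\le r$ and all $0<\eta\le1/2$ there is a polynomial-time map $\Ext$ on $r$ bits, with seed length at most $c_2\log(r/\eta)$ and at least $g/2$ output bits, with the following property. If the input is uniform on a set of size at least $2^g$ and the seed is uniform, then the output is $\eta$-close to uniform.
\end{fact}

\begin{fact}[Schwartz--Zippel with multiplicities; \cite{DKSS13}]\label{fact:sz}
A nonzero polynomial that vanishes to order $\mu$ at every point of $\F_q^d$ has degree at least $\mu q$.
\end{fact}

\subsection{Somewhere condensers and curves}

The first lemma is Zuckerman's somewhere condenser \cite{Zuc07}, stated as a counting bound.

\begin{lemma}\label{lem:somewhere}
For every $0<\beta\le1/4$ there is a constant $c_3$ such that the following holds whenever $0<\theta\le1/2$ and $\theta^{c_3}r\ge c_3$. There are polynomial-time maps $G_1,\dots,G_J:\zo^r\to\zo^b$, with $J\le\theta^{-c_3}$ and $\theta^{c_3}r\le b\le2\theta r$, such that for all sets $B_i$ of size at most $2^{(1-\beta)b}$, at most $2^{\theta r}$ strings $x$ satisfy $G_i(x)\in B_i$ for every $i$.
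\end{lemma}
\begin{proof}
Given a string of length $r'$, let $p$ be the least prime with $3p\ge r'$, so that $3p=(1+o(1))r'$. Read the string as $(u,v,w)\in\F_{2^p}^3$. Its two \emph{children} are the line $(u,v)$ and the point $(w,uw+v)$ on that line. Each child has $2p$ bits, and together they determine the string.

Suppose each child is restricted to a set of size at most $2^{2p\sigma}$, where $\sigma\le1-\beta$. By Fact~\ref{fact:inc}, the parent is restricted to a set of size
\[
 O\big(2^{2p\sigma(3/2-\gamma)}\big)\le2^{(1-\gamma/4)\sigma r'},
\]
provided that $\sigma r'$ exceeds a constant depending on $\beta$.

Let $I=O_\beta(\log(1/\theta))$ be least with $(1-\gamma/4)^I\le\theta$, and let the $G_i(x)$ be the $J=2^I$ descendants of $x$ at depth $I$. Then $(2/3)^Ir\le b\le r$. Apply the bound above from the leaves to the root, starting from $\sigma=1-\beta$. The proviso holds throughout if $c_3$ is large, and we obtain the counting bound. Finally, let the $B_i$ be the images of any set of $\lfloor2^{(1-\beta)b}\rfloor$ strings. The counting bound then gives $b\le2\theta r$.
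\end{proof}

The second lemma follows the Kakeya argument of \cite{DKSS13}. A \emph{curve} is a map $f:\F_q\to\F_q^d$ whose coordinates are polynomials of degree less than $R$. It is \emph{$A$-rich} if $f(y)\in A$ for at least $\delta q$ values of $y$.

\begin{lemma}\label{lem:kakeya}
Let $0<\delta\le1/2$ and $A\subseteq\F_q^d$. The union $V$ of the images of all $A$-rich curves satisfies
\[
 |V|\le(d\ln q+2)\,(2R/\delta)^d\,|A|.
\]
\end{lemma}
\begin{proof}
Assume $V$ is nonempty. By a union bound, $\tau=\lceil(d\ln q+1)q^d/|V|\rceil$ random translates of $V$ cover $\F_q^d$ with positive probability. Fix such a cover, and let $A'$ be the union of the corresponding translates of $A$. Then every point lies on an $A'$-rich curve, and $|A'|\le\tau|A|$. It suffices to show that $|A'|\ge(\delta q/2R)^d$.

Suppose not. Let $\mu$ be a large integer and $\Delta=\lfloor\delta q\mu/R\rfloor$. Then $\binom{\Delta+d}{d}>|A'|\binom{2\mu+d-1}{d}$, so some nonzero polynomial of degree at most $\Delta$ vanishes to order $2\mu$ on $A'$. Each of its Hasse derivatives of order less than $\mu$ vanishes to order at least $\mu$ on $A'$. The restriction of such a derivative to an $A'$-rich curve has degree at most $\Delta(R-1)<\delta q\mu$, so it is zero. Hence the polynomial vanishes to order $\mu$ everywhere. Since $\Delta<\mu q$, this contradicts Fact~\ref{fact:sz}.
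\end{proof}

\subsection{Proof of Lemma~\ref{lem:tight}}

Put $\rho=2r/(\delta h)\ge4$, so that $h\ge\rho^{c_1}$. Hidden constants depend only on $\alpha$, and all estimates below hold once $c_1$ is large enough.

\paragraph{The construction.}
Let $\beta=\min\{\alpha/4,1/(4c_2)\}$ and $\theta=h/(64r)$. Lemma~\ref{lem:somewhere} gives maps $G_1,\dots,G_J$ with $J=\rho^{O(1)}$ and $\sqrt h\le b\le h/32$. Put
\[
 g=\lceil h/8\rceil,\qquad I=\lceil r/g\rceil,\qquad R=IJ=\rho^{O(1)},\qquad \eta=2^{-2\beta b}.
\]
Let $q$ be the least power of two that is at least $(2R/\delta)^{8/\alpha}$, and let $d=\lfloor h/(16\log q)\rfloor$. Then $\log q=O(\log\rho)$, $d\ge\sqrt h$, and $d\log q\ge h/32\ge b$.

Since $r\le h^2$, we have $c_2\log(r/\eta)\le b$. So Fact~\ref{fact:ext}, after truncating the output, gives an extractor $\Ext:\zo^r\times\zo^b\to\F_q^d$ for sets of size $2^g$, with error $\eta$. For $0\le j\le I$, let $u_j(x)$ be $x$ with all but its first $jg$ bits set to zero. The \emph{rows} of $x$ are the $R$ points
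\[
 \Ext(u_j(x),G_i(x)),\qquad 1\le j\le I,\quad 1\le i\le J.
\]
Let $f_x$ be the curve that passes through the rows at $R$ fixed elements of $\F_q$. The reducer is $C(x,y)=f_x(y)$ for $y\in\F_q$. It has the required seed and output lengths.

\begin{claim}\label{claim:rows}
If $V\subseteq\F_q^d$ has density at most $\eta$, then at most $2^{h/2}$ strings have all their rows in $V$.
\end{claim}
\begin{proof}
Let $B(u)=\{z:\Ext(u,z)\in V\}$, and call $u$ \emph{heavy} if $|B(u)|>2\eta2^b$. By the extractor property, fewer than $2^g$ strings are heavy. If $u$ is not heavy, then $|B(u)|\le2^{(1-\beta)b}$.

Suppose all rows of $x$ lie in $V$. Let $j\ge1$ be the largest index for which $u_j(x)$ is heavy, or let $j=0$ if there is none. There are at most $(I+1)2^g$ choices for the pair $(j,u_j(x))$. If $j=I$, this determines $x$. Otherwise there are at most $2^g$ further choices for $u=u_{j+1}(x)$. This string is not heavy, and $G_i(x)\in B(u)$ for all $i$. So Lemma~\ref{lem:somewhere} leaves at most $2^{h/64}$ choices for $x$. The total is at most $(I+1)2^{2g+h/64}\le2^{h/2}$.
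\end{proof}

\paragraph{Decoding.}
Fix $S$ with $|S|\le2^h$. Let $A$ be the set of points $z$ such that, for some $y$, more than $2^hq^{-(1-\alpha)d}$ strings $x\in S$ have $f_x(y)=z$. Then $|A|\le q^{(1-\alpha)d+1}$. By Lemma~\ref{lem:kakeya}, the union $V$ of the $A$-rich curves has density at most
\[
 (d\ln q+2)\,q^{\alpha d/8-\alpha d+1}\le q^{-\alpha d/2}\le\eta.
\]
By Claim~\ref{claim:rows}, the set $S_0=\{x:f_x\text{ is }A\text{-rich}\}$ has size at most $2^{h/2}$.

Let $\Lambda(y,z)=S_0$ if $z\in A$, and $\Lambda(y,z)=S_0\cup\{x\in S:f_x(y)=z\}$ otherwise. A string in $S_0$ is always listed. Any other $x\in S$ is listed unless $f_x(y)\in A$, which has probability less than $\delta$. Finally, $d\log q\ge h/16-\log q$, so
\[
 |\Lambda(y,z)|\le2^{h/2}+2^hq^{-(1-\alpha)d}\le2^{h-(1-2\alpha)h/16}.
\]
This proves Lemma~\ref{lem:tight}.\qed

\section{Folded Reed--Solomon codes}\label{sec:frs}

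We prove Lemma~\ref{lem:code} by the argument of Guruswami and Rudra \cite{GR08}, with parameters chosen for large input lists.

\paragraph{The code.}
Let $D=2^s$ and $w=2k+\lceil60r/(\delta D)\rceil$. Let $q$ be the least power of two greater than $Dw+1$. Then $q\le n^6$, so $\log q\le L$, and a generator $\gamma$ of $\F_q^\times$ can be found in time $\poly(n)$. View $x$ as the coefficient vector of a polynomial $f\in\F_q[X]$ of degree less than $r$. For $0\le j<D$ put
\[
 x_j=\big(f(\gamma^{jw}),f(\gamma^{jw+1}),\dots,f(\gamma^{jw+w-1})\big).
\]
The evaluation points are distinct, and $m=w\log q$ satisfies the first item of the lemma.

\paragraph{Interpolation.}
Fix $a$ and the sets $W_j$. For each $j$, each $v\in W_j$ and each $0\le i\le w-a$, form the point $(\gamma^{jw+i},v_i,\dots,v_{i+a-1})\in\F_q^{a+1}$. There are at most $Dw2^a$ such points. Vanishing to order $a+1$ at one point imposes $\binom{2a+1}{a+1}\le4^a$ linear conditions, so there are at most $Dw8^a$ conditions in all. More than $Dw8^a$ monomials have degree at most $Dw/2^a$ in $X$ and degree at most $15$ in each of $Y_1,\dots,Y_a$. Hence some nonzero polynomial $\Phi(X,Y_1,\dots,Y_a)$ with these degrees vanishes to order $a+1$ at all the points.

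Suppose $x_j\in W_j$ for at least $\delta D$ indices $j$. Then
\[
 \Phi\big(X,f(X),f(\gamma X),\dots,f(\gamma^{a-1}X)\big)
\]
has at least $\delta Dw(a+1)/2$ roots, counted with multiplicity, because $w\ge2a$. Its degree is at most $Dw/2^a+15ar\le\delta Dw/8+\delta Dwa/4$. So it is the zero polynomial.

\paragraph{Counting solutions.}
The polynomial $X^{q-1}-\gamma$ is irreducible over $\F_q$, and $f(\gamma X)\equiv f(X)^q$ modulo it \cite{GR08}. In the field $\F_q[X]/(X^{q-1}-\gamma)$, the element $f$ is therefore a root of $\Phi(X,Y,Y^q,\dots,Y^{q^{a-1}})$. This polynomial in $Y$ is nonzero, since $\deg_X\Phi<q-1$ and $15<q$. Its degree is less than $q^a$. As $r<q-1$, distinct messages give distinct field elements. So there are at most $q^a\le2^{aL}$ such messages.\qed

\begin{thebibliography}{HLMRZ25}\small
\bibitem[AK19]{AK19} B.~Applebaum and E.~Kachlon. Sampling graphs without forbidden subgraphs and unbalanced expanders with negligible error. FOCS 2019.
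\bibitem[BGK06]{BGK06} J.~Bourgain, A.~Glibichuk and S.~Konyagin. Estimates for the number of sums and products and for exponential sums in fields of prime order. \emph{J. London Math. Soc.}, 2006.
\bibitem[BKSSW10]{BKSSW10} B.~Barak, G.~Kindler, R.~Shaltiel, B.~Sudakov and A.~Wigderson. Simulating independence: new constructions of condensers, Ramsey graphs, dispersers, and extractors. \emph{J. ACM}, 2010.
\bibitem[BKT04]{BKT04} J.~Bourgain, N.~Katz and T.~Tao. A sum-product estimate in finite fields, and applications. \emph{GAFA}, 2004.
\bibitem[BMRV02]{BMRV02} H.~Buhrman, P.~B.~Miltersen, J.~Radhakrishnan and S.~Venkatesh. Are bitvectors optimal? \emph{SIAM J. Comput.}, 2002.
\bibitem[CGRZ24]{CGRZ24} E.~Chattopadhyay, M.~Gurumukhani, N.~Ringach and Y.~Zhao. Two-sided lossless expanders in the unbalanced setting. arXiv:2409.04549.
\bibitem[CRT23]{CRT23} I.~Cohen, R.~Roth and A.~Ta-Shma. HDX condensers. FOCS 2023.
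\bibitem[CRVW02]{CRVW02} M.~Capalbo, O.~Reingold, S.~Vadhan and A.~Wigderson. Randomness conductors and constant-degree lossless expanders. STOC 2002.
\bibitem[DKSS13]{DKSS13} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. \emph{SIAM J. Comput.}, 2013.
\bibitem[DW11]{DW11} Z.~Dvir and A.~Wigderson. Kakeya sets, new mergers, and old extractors. \emph{SIAM J. Comput.}, 2011.
\bibitem[Gol24]{Gol24} L.~Golowich. New explicit constant-degree lossless expanders. SODA 2024.
\bibitem[GR08]{GR08} V.~Guruswami and A.~Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. \emph{IEEE Trans. Inf. Theory}, 2008.
\bibitem[GUV09]{GUV09} V.~Guruswami, C.~Umans and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J. ACM}, 2009.
\bibitem[HLMRZ25]{HLMRZ25} J.-T.~Hsieh, A.~Lubotzky, S.~Mohanty, A.~Reiner and R.~Y.~Zhang. Explicit lossless vertex expanders. arXiv:2504.15087.
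\bibitem[HS26]{HS26} I.~M.~Hair and A.~Sahai. List recovery for random low-rate linear codes. arXiv:2605.30101.
\bibitem[KT22]{KT22} I.~Kalev and A.~Ta-Shma. Unbalanced expanders from multiplicity codes. RANDOM 2022.
\bibitem[LRVW03]{LRVW03} C.-J.~Lu, O.~Reingold, S.~Vadhan and A.~Wigderson. Extractors: optimal up to constant factors. STOC 2003.
\bibitem[NT99]{NT99} N.~Nisan and A.~Ta-Shma. Extracting randomness: a survey and new constructions. \emph{JCSS}, 1999.
\bibitem[NZ96]{NZ96} N.~Nisan and D.~Zuckerman. Randomness is linear in space. \emph{JCSS}, 1996.
\bibitem[Raz05]{Raz05} R.~Raz. Extractors with weak random seeds. STOC 2005.
\bibitem[RSW06]{RSW06} O.~Reingold, R.~Shaltiel and A.~Wigderson. Extracting randomness via repeated condensing. \emph{SIAM J. Comput.}, 2006.
\bibitem[Sie04]{Sie04} A.~Siegel. On universal classes of extremely random constant-time hash functions. \emph{SIAM J. Comput.}, 2004.
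\bibitem[TUZ07]{TUZ07} A.~Ta-Shma, C.~Umans and D.~Zuckerman. Lossless condensers, unbalanced expanders, and extractors. \emph{Combinatorica}, 2007.
\bibitem[Vad12]{Vad12} S.~Vadhan. Pseudorandomness. \emph{Found. Trends Theor. Comput. Sci.}, 2012.
\bibitem[WZ99]{WZ99} A.~Wigderson and D.~Zuckerman. Expanders that beat the eigenvalue bound: explicit construction and applications. \emph{Combinatorica}, 1999.
\bibitem[Zuc07]{Zuc07} D.~Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. \emph{Theory of Computing} 3:103--128, 2007.
\end{thebibliography}

\appendix
\section{List recovery with linear output lists}\label{app}

\begin{corollary}
With the parameters of Theorem~\ref{thm:main} and $\eps<1/2$, there is an explicit code on $n$ message bits, of rate $2^{-\poly(\lambda)}$ and alphabet size at most $2^{(1+\alpha)k+\poly(\lambda)}$, with the following property. Let $\eps<\zeta\le1$ and $\ell<(\zeta-\eps)2^k$. Given a list of at most $\ell$ symbols at each coordinate, at most $\ell/(\zeta-\eps)$ codewords agree with the lists in at least a $\zeta$ fraction of the coordinates.
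\end{corollary}
\begin{proof}
Let $C$ be the reducer of Theorem~\ref{thm:main}, with $D$ seeds, and encode $x$ as $(C(x,y))_y$. This map is injective because $\eps<1/2$. The rate and alphabet size follow from the seed and output lengths.

Let $S$ be any set of at most $2^k$ messages with agreement at least $\zeta$, and decode $C$ with respect to $S$. For each $x\in S$ there are at least $(\zeta-\eps)D$ coordinates $y$ at which $C(x,y)$ is in the given list and $(y,C(x,y))$ decodes to $x$. These pairs are distinct for distinct $x$, and the lists contain at most $\ell D$ pairs in total. Hence $|S|\le\ell/(\zeta-\eps)<2^k$. So there are fewer than $2^k$ such messages, and we may take $S$ to be all of them.
\end{proof}

\end{document}
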